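\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{que}[thm]{Question}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newtheorem*{notelit}{Note on the literature}

\newcommand\st{\operatorname{st}}
\newcommand\mS{\mathcal S}
\newcommand\tX{\widetilde X}
\newcommand\bA{\mathbb A}
\newcommand\bS{\mathbb S}

\title{Surface subgroups of hyperbolic groups acting on expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a non-elementary word-hyperbolic group has a quasiconvex closed surface subgroup if it acts properly and cocompactly on a triangle complex whose vertex links are sufficiently good expanders. The condition is local, and it involves neither curvature nor the hyperbolicity constant. This answers Gromov's surface subgroup question for a class of Kazhdan groups. The class contains the random groups of the triangular model at every density between $1/3$ and $1/2$, together with all their non-elementary hyperbolic quotients.
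\end{abstract}
\maketitle

\section{Introduction}

A \emph{triangle complex} is a connected $2$--complex that is the union of its $2$--cells, each of which is attached along a path of three edges. The links of its vertices are graphs, in which loops and multiple edges are allowed. A finite graph is a \emph{$\lambda$--expander} if it is connected and all eigenvalues of its simple random walk, other than $\pm1$, lie in $[-\lambda,\lambda]$. Following Kim~\cite{Kim}, we write $\mS$ for the class of groups having a subgroup isomorphic to the fundamental group of a closed hyperbolic surface.

\begin{que}[Gromov]\label{que:gromov}
Does $\mS$ contain all one-ended word-hyperbolic groups?
\end{que}

The answer is yes for cocompact lattices in rank one Lie groups~\cite{KM,Ham,KR}, for graphs of free groups with cyclic edge groups~\cite{Cal08,Wil18}, for Coxeter groups~\cite{GLR} and for graph products of finite groups~\cite{Kim}. Kim pointed out that the examples known in 2012 were all virtually special. At the opposite extreme lie the groups with Kazhdan's property (T), which fix a point whenever they act on a CAT(0) cube complex~\cite{NR}. Surface subgroups of such groups have been found through homogeneous dynamics~\cite{Ham}, through the randomness of long relators~\cite{CW}, and by computer search in particular buildings~\cite{KV}.

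The usual way to certify property (T) is local: one checks that the links of a triangle complex expand~\cite{BS,Zuk}. We show that a certificate of the same kind produces surfaces.

\begin{thm}\label{thm:main}
There is an absolute constant $A$ with the following property. Let $G$ be a non-elementary word-hyperbolic group acting properly and cocompactly on a triangle complex $Y$. Suppose that, for some $N\ge4$, every vertex link of $Y$ has at most $N$ edges and is a $(\log_2N)^{-A}$--expander. Then $G$ contains a quasiconvex subgroup isomorphic to the fundamental group of a closed orientable hyperbolic surface.
\end{thm}

In the standard constructions the links are $N^{-\epsilon}$--expanders, so the hypothesis holds once they are large. The links may have small girth and need not be isomorphic to one another. The number of orbits of cells and the hyperbolicity constant are unrestricted. We do not assume that $G$ is torsion-free or residually finite, or that $Y$ is simply connected. The last point makes the conclusion stable under quotients.

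\begin{cor}\label{cor:quot}
Let $X$ be a finite triangle complex whose links are as in Theorem~\ref{thm:main}. Then every non-elementary word-hyperbolic quotient of $\pi_1(X)$ is in $\mS$.
\end{cor}

A random group in \.Zuk's \emph{triangular model} at density $d$ has $n$ generators and $\lfloor n^{3d}\rfloor$ relators, chosen independently and uniformly among the cyclically reduced words of length three.

\begin{cor}\label{cor:random}
Let $1/3<d<1/2$. With probability tending to $1$ as $n\to\infty$, a random group in the triangular model at density $d$ is in $\mS$, and so are all its non-elementary word-hyperbolic quotients.
\end{cor}

We do not settle Question~\ref{que:gromov} in general. The expansion we need is much stronger than \.Zuk's condition for property (T).

The surface will be made of wide annuli, glued to each other along a ribbon graph. If the annuli and the gluing are random, then expansion makes it exponentially unlikely that a geodesic of the surface returns near its starting point. The annuli have essential cores, so no harm is done if the gluing wraps several times around one of them. Closing up the surface is therefore a finite linear problem, and we solve it while avoiding all the unlikely returns at one large scale.

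Section~\ref{sec:prelim} collects facts on expanders, Markov chains and quasigeodesics. In Section~\ref{sec:label} we define random maps from triangulated surfaces and estimate the probability of a return. The annuli and their junctions are introduced in Section~\ref{sec:annuli}, and the ribbon graph is built in Section~\ref{sec:remove}. Theorem~\ref{thm:main} and its corollaries are proved in Section~\ref{sec:close}.

\begin{notelit}
\begin{enumerate}
\item The closest earlier result is that of Calegari and Walker~\cite{CW}, for random groups with a fixed number of generators and long relators. Like their proof, and like that of Kahn and Markovic~\cite{KM}, ours assembles a surface from a nearly equidistributed family of pieces.
\item Linear gluing equations for ribbon graphs whose boundary covers prescribed curves, and the passage to a finite cover that matches the boundaries, come from Calegari~\cite{Cal08,Cal09}, Kim and Wilton~\cite{KW} and Wilton~\cite{Wil18}. A related use of rational solutions appears in Bowen's work~\cite{Bow}.
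\item Lemma~\ref{lem:three} is a form of the spectral descent estimate in~\cite{DJ,Opp}. The correction in Lemma~\ref{lem:cycle} is in the spirit of the gadgets used for fractional decompositions of graphs~\cite{BKLMO}.
\item Gromov and Whyte asked the weaker question whether a one-ended hyperbolic group that is not virtually a surface group has a non-free subgroup of infinite index. Wilton~\cite{Wil24} proved this for cubulated groups. Theorem~\ref{thm:main} gives it for the Kazhdan groups considered here.
\end{enumerate}
Our proof uses no earlier theorem on the existence of surface subgroups.
\end{notelit}

\section{Preliminary on expanders and closed paths}\label{sec:prelim}

We fix $G,Y,N$ as in Theorem~\ref{thm:main}, with $A=13500$, and put
\[
m=100\lceil\log_2N\rceil,\qquad \lambda=m^{-1500}.
\]
Since $m\le(\log_2N)^9$, the links of $Y$ are $\lambda$--expanders.

\subsection{Colored complexes}
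A complex is \emph{colored} if its vertices have colors $1,2,3$ and each triangle has one vertex of each color. The \emph{type} of an edge is the pair of colors of its ends. The links of a colored complex are bipartite.

\begin{lem}\label{lem:reduce}
After replacing $G$ by a subgroup of finite index, there is a colored triangle complex $\tX$ with a free, cocompact, color-preserving action of $G$ and invariant positive weights on its triangles. The links of $\tX$ are connected, and their weighted random walks satisfy the following.
\begin{enumerate}
\item[(E1)] One step, as an operator from one side of a link to the other, has norm at most $\lambda$ on functions of mean zero.
\item[(E2)] After at least $m/10$ steps from any vertex, the walk has density within $m^{-10}$ of $1$ with respect to the stationary measure on the side it occupies.
\end{enumerate}
\end{lem}

\begin{proof}
Color the corners of each triangle of $Y$ in all six ways. Glue these colored triangles along an edge of $Y$ whenever they color its ends in the same way. Each link of the resulting complex is a component of the bipartite double cover of a link of $Y$. It satisfies (E1) and has at most $2N$ edges. The density after $j$ steps therefore differs from $1$ by at most $2N\lambda^j$, which gives (E2). As $Y$ and its links are connected, the complex has at most six components. Let $Y'$ be one of them, and replace $G$ by its stabilizer.

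Choose a free $G$--set with a finite-to-one equivariant map onto the vertices of $Y'$. A cell of $\tX$ is a cell of $Y'$ together with a preimage of each of its vertices. The weight of a triangle is the reciprocal of the number of triangles with the same image in $Y'$. A step in a link of $\tX$ is a step in a link of $Y'$ followed by a uniform choice of preimage, so (E1) and (E2) persist.
\end{proof}

Put $X=G\backslash\tX$, and normalize the weights to a probability measure $\pi$ on the triangles of $X$. For a vertex or an edge $c$, let $\pi(c)$ be the total weight of the triangles containing $c$. On the weighted $\ell^2$--space of triangles of $\tX$, let $E_i$ be the conditional expectation given the vertex of color $i$, and let $E_{ij}$ be the conditional expectation given the edge of type $\{i,j\}$. Condition (E1) says that $\|E_{ij}E_{ik}-E_i\|\le\lambda$ for distinct $i,j,k$.

\begin{lem}\label{lem:three}
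If $i,j,k$ are distinct, then $\|E_{ij}E_{ik}E_{jk}\|\le4\lambda$.
\end{lem}

\begin{proof}
Let $t=\max_{i\ne j}\|E_iE_j\|$. The edges of each type form a connected graph on which $G$ acts freely and cocompactly. As $G$ is not amenable, Kesten's criterion gives $t<1$. Let $f=E_if$ and $g=E_jg$ be unit vectors, and put $a=\|E_kf\|\le t$ and $b=\|E_kg\|\le t$. Applying (E1) at the vertices of color $k$, we get
\[
|\langle f,g\rangle|\le ab+\lambda\sqrt{(1-a^2)(1-b^2)}\le ab+\lambda(1-ab)\le\lambda+(1-\lambda)t^2.
\]
Hence $t\le\lambda+(1-\lambda)t^2$, and so $t\le\lambda/(1-\lambda)\le2\lambda$. The product in the statement is within $\lambda$ of $E_iE_{jk}=E_iE_{ik}E_{jk}$, which is within $\lambda$ of $E_iE_k$.
\end{proof}

\subsection{Closed paths in Markov chains}
Let $P$ be a Markov chain on a finite set, with positive stationary measure $\omega$, and put $q(x,y)=\omega(x)P(x,y)$. For a closed path $z=(z_i)_{i\in\mathbb Z/k}$ put $\beta(z)=\prod_iP(z_i,z_{i+1})$. If $\nu$ is a rotation-invariant signed measure on such paths, let $\partial\nu$ be the law of $(z_0,z_1)$. It is a \emph{circulation}: a function on pairs whose two marginals agree.

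\begin{lem}\label{lem:cycle}
Suppose $|P^j(x,y)/\omega(y)-1|\le\epsilon$ for all $x,y$ and all $j\ge\lfloor k/2\rfloor-1$, where $k\epsilon\le1/100$.
\begin{enumerate}
\item If $\xi$ is a circulation of total mass zero and $|\xi|\le tq$, then $\xi=\partial\nu$ for a rotation-invariant signed measure $\nu$ with $|\nu|\le8kt\beta$.
\item There is a rotation-invariant probability measure $\nu$ with $\partial\nu=q$ and $\beta/2\le\nu\le2\beta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Write $k-1=n+n'$ with $|n-n'|\le1$, and let $\xi_1$ be the marginal of $\xi$. A \emph{bridge} is a path of the chain conditioned on its endpoints. Define two signed measures on closed paths.
\begin{itemize}
\item Choose $(x,y)$ by $\xi$ and $z$ by $\omega$. Follow the step $xy$, an $n$--bridge from $y$ to $z$, and an $n'$--bridge from $z$ to $x$.
\item Choose $x$ by $\xi_1$ and $(z',z)$ by $q$. Follow an $n$--bridge from $x$ to $z'$, the step $z'z$, and an $n'$--bridge from $z$ to $x$.
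\end{itemize}
Both are bounded in absolute value by $4t\beta$. Count the steps used by their difference. The bridges cancel, and the step $z'z$ is weighted by the total mass of $\xi_1$, which is zero. So the count is $\xi$. Take $\nu$ to be the sum of the $k$ rotations of this difference.

(2) The total mass of $\beta$ is $c=\operatorname{tr}P^k\in[1-\epsilon,1+\epsilon]$, and $\partial\beta(x,y)=P(x,y)P^{k-1}(y,x)$. So (1) applies to $q-\partial\beta/c$ with $t=3\epsilon$. Add the resulting measure to $\beta/c$.
\end{proof}

Applying (2) to the chain of windows of a fixed length, we obtain measures on closed paths in which every such window has exactly its stationary law.

\subsection{A criterion for quasigeodesics}

\begin{lem}\label{lem:local}
Given $\delta$, the following holds for all large even $K$. Let $z_0,\dots,z_n$ be an edge path in a $\delta$--hyperbolic graph, and suppose $d(z_i,z_j)>\sqrt K$ whenever $K\le|i-j|\le4K$. Then $d(z_0,z_n)\ge n/(3K)-C$, where $C$ depends only on $K$ and $\delta$.
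\end{lem}

\begin{proof}
Put $l=5K/2$, and let $b_j$ be a center of the triangle $z_{(j-1)l},z_{jl},z_{(j+1)l}$. We show that $d(b_j,b_{j+1})\ge\sqrt K-O(\log K)$ and that the Gromov product of $b_{j-1}$ and $b_{j+1}$ at $b_j$ is $O(\log K)$. The usual estimate for broken geodesics~\cite[Chapter 5]{GH} then gives $d(b_1,b_k)\ge k-1$, and the lemma follows.

Each of these statements involves $O(K)$ points. By tree approximation~\cite[Chapter 2]{GH} we may work in a tree, at the cost of additive errors $O(\log K)$. There we interpolate to get a continuous path $y$ such that
\[
d(y_s,y_t)\ge\sqrt K-O(\log K)>0\qquad\text{for }K+1\le|s-t|\le4K-1.
\]

We claim that $y_s\ne y_t$ whenever $|s-t|\ge K+1$. Otherwise take a closed subpath of least duration $T\ge K+1$. Then $T\ge3(K+1)$. Cut it into three arcs of equal duration. The median of the three cut points lies on each arc. This gives a closed subpath with duration in $[T/3,T)$, a contradiction.

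The median $\mu_j$ of $y_{(j-1)l},y_{jl},y_{(j+1)l}$ is visited both before and after time $jl$. By the claim, both visits are within $K+1$ of $jl$. Comparing the later visits to $\mu_j$ and $\mu_{j+1}$, we get $d(\mu_j,\mu_{j+1})\ge\sqrt K-O(\log K)$. By the claim again, each $\mu_{j\pm1}$ is joined to $y_{(j\pm1)l}$ by a subpath that misses $\mu_j$. Hence $\mu_j$ lies between $\mu_{j-1}$ and $\mu_{j+1}$.
\end{proof}

\section{Random labelings of triangulated surfaces}\label{sec:label}

From now on $K$ is an even integer, which we take as large as needed. Constants in $O(\cdot)$ may depend on $X$ and $m$, but not on $K$.

A \emph{colored surface} is a simply connected, colored, triangulated surface, possibly with boundary, whose interior vertices have degrees between $m$ and $4m$. We write $\st v$ and $\st e$ for the union of the triangles containing a vertex $v$ or an edge $e$. A \emph{fan} is a sequence of consecutive triangles around a vertex. A \emph{labeling} of a colored complex is a color-preserving combinatorial map to $X$.

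Suppose $F$ is obtained by gluing colored triangles along edges in the pattern of a tree. Its \emph{walk law} is the probability measure
\[
\pi(\phi)=\prod_f\pi(\phi f)\Big/\prod_e\pi(\phi e)
\]
on labelings, where $f$ runs over the triangles and $e$ over the glued edges. It is sampled by choosing one triangle according to $\pi$ and then crossing edges at random. It restricts to the walk law on every subtree. On a fan, it is the law of a stationary walk in a link.

\begin{lem}\label{lem:star}
Consider a colored star with center $v$ and $k$ triangles, where $m\le k\le4m$. Put $\beta(\phi)=\pi(\phi v)\prod_f\pi(\phi f)/\prod_e\pi(\phi e)$, where $e$ runs over the edges at $v$. There is a probability measure $\nu$ on its labelings, invariant under color-preserving symmetries, such that:
\begin{enumerate}
\item $\beta/2\le\nu\le2\beta$;
\item on every fan of at most $8$ triangles, $\nu$ restricts to the walk law;
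\item on every fan of at most $k/2+2$ triangles, the restriction of $\nu$ is at most $4$ times the walk law.
\end{enumerate}
\end{lem}

\begin{proof}
Fix the image $x$ of $v$. Consider the chain whose states are the labeled fans of $8$ triangles at $x$ that start with a given edge type, and whose steps advance by two triangles. Its closed paths of length $k/2$ are the labeled stars at $x$. By (E2), Lemma~\ref{lem:cycle}(2) applies. Sum the resulting measures with weights $\pi(x)$, and average over reflections. This gives (1) and (2). For (3), use (1), and apply (E2) to the complementary fan.
\end{proof}

We fix these measures, and denote them all by $\nu$. Let $U$ be a finite set of interior vertices of a colored surface. Consider families $\phi=(\phi_v)_{v\in U}$ of labelings of the stars $\st v$ that agree on common triangles. Give such a family the weight
\[
W_U(\phi)=\prod_{v\in U}\nu(\phi_v)\prod_{f\subseteq U}\pi(\phi f)\Big/\prod_{e\subseteq U}\pi(\phi|_{\st e}),
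\]
where $e$ and $f$ run over the edges and triangles with all their vertices in $U$.

Say that $v\in U$ is \emph{removable} if its neighbors in $U$ form a nonempty arc of at most $5$ vertices in its link. The stars of these neighbors determine the labeling of a fan $F$ at $v$, which has at most $6$ triangles. The factors of $W_U$ that involve $v$ multiply to $\nu(\phi_v)/\pi(\phi|_F)$. So Lemma~\ref{lem:star}(2) shows that
\begin{equation}\label{eq:remove}
\text{if $v$ is removable, then $W_{U\smallsetminus\{v\}}$ is a marginal of $W_U$.}
\end{equation}

We use two standard facts about simply connected simplicial $2$--complexes whose links have girth at least $6$; see~\cite[Section 7]{JS}. Let $Q$ be a convex subcomplex, for instance a vertex. A \emph{parent} of a vertex is a neighbor that is closer to $Q$.
\begin{enumerate}
\item[(P1)] A vertex outside $Q$ has one parent or two adjacent parents.
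\item[(P2)] Adjacent vertices at the same positive distance from $Q$ have a common parent.
\end{enumerate}

\begin{lem}\label{lem:collapse}
Suppose $U$ spans a simply connected subcomplex and contains the vertices of a geodesic edge path $\sigma=(x_0,\dots,x_n)$. Then $W_U$ is a probability measure, and $W_\sigma$ is a marginal of it.
\end{lem}

\begin{proof}
Apply (P1) and (P2) in the span of $U$, with $Q=\{x_0\}$. Delete the vertices outside $\sigma$ in order of decreasing distance from $x_0$. When we reach a vertex $v$ at distance $j$, its remaining neighbors are its parents, at most two vertices at distance $j$ adjacent to these parents, and possibly $x_{j+1}$. If $x_{j+1}$ occurs, then $x_j$ is a neighbor of $v$ by (P1). So $v$ is removable, and \eqref{eq:remove} applies. Removing $x_n,\dots,x_1$ in turn shows that the total mass is $1$.
\end{proof}

\begin{defn}
A labeled geodesic edge path is \emph{bad} if its length is between $K$ and $4K$, and the endpoints of a lift of its image to $\tX$ are at distance at most $\sqrt K$.
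\end{defn}

\begin{prop}\label{prop:return}
In the situation of Lemma~\ref{lem:collapse}, the $W_U$--probability that $\sigma$ is bad is at most $\lambda^{K/5}$.
\end{prop}

\begin{proof}
We may take $U=\sigma$ and $K\le n\le4K$. Put $e_i=x_{i-1}x_i$. For $0<i<n$, the edges $e_i$ and $e_{i+1}$ divide $\st x_i$ into two fans; let $F_i$ be a smaller one. It has at least two triangles, as $\sigma$ is geodesic. Extend each $F_i$ by one triangle at each end, and glue consecutive extended fans along the stars of the $e_i$. The triangles are glued in the pattern of a tree. By Lemma~\ref{lem:star}(2) and (3), the law that $W_\sigma$ induces on this complex is at most $4^n$ times the walk law.

Consider the path in this tree that runs through $F_1,\dots,F_{n-1}$. It is a sequence of triangles, and it crosses at least one edge at $x_i$ inside each $F_i$. Consecutive crossed edges have different types. If only two types were crossed while passing through $F_i,\dots,F_{i+3}$, then all the edges crossed there would have a common vertex. That vertex would be within distance $1$ of both $x_i$ and $x_{i+3}$, which is impossible. So in each such block, some three consecutive crossed edges have three different types.

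Under the walk law, the lift of this sequence of triangles to $\tX$ is a Markov chain. Its transition operator is a product of projections $E_{ij}$, and has norm at most $(4\lambda)^{n/4-1}$ by Lemma~\ref{lem:three}. The first triangle contains the lift of $x_0$, and the last contains the lift of $x_n$. Only $e^{O(\sqrt K)}$ triangles meet a ball of radius $\sqrt K$ in $\tX$. By the Cauchy--Schwarz inequality, $\sigma$ is bad with probability at most
\[
e^{O(\sqrt K)}\,4^n(4\lambda)^{n/4-1}\le\lambda^{K/5}.\qedhere
\]
\end{proof}

\section{Annuli and junctions}\label{sec:annuli}

Put $D=5K$, $M=m^{25K}$ and $\ell=40M$. Note that $\lambda^{K/5}=M^{-12}$.

\subsection{Annuli}
Let $H$ be the colored plane with all degrees equal to $m$. Since $4$ divides $m$, it contains a line $L$, with vertices of colors $2$ and $3$, that has $m/2$ triangles on each side at every vertex. This line is convex. Call a vertex \emph{inner} if it is within distance $D$ of $L$, or if it is at distance $D+1$ and has color $1$. The \emph{strip} $\bS$ is the union of the stars of the inner vertices.

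A vertex of $\bS$ that is not inner has color $2$ or $3$. By (P1) and (P2), its inner neighbors form an arc of at most four vertices, which begins and ends with color $1$. So the arc has one or three vertices, and the vertex lies in a fan of two or four triangles of $\bS$. Thus $\bS$ is a colored surface with two boundary lines, and its interior vertices are the inner ones.

Let $\bA$ be the quotient of $\bS$ by the translation along $L$ through $\ell$ edges. This annulus has fewer than $M^2/10$ vertices. Its boundary has the same number $n_0$ of vertices of color $2$ and of color $3$.

The \emph{ancestors} of a vertex are the vertices of $L$ reached from it by repeatedly passing to a parent. For an interval $I\subseteq L$, let $U_I$ be the set of inner vertices all of whose ancestors lie in $I$. Its span collapses onto $I$, layer by layer, and so is contractible.

\begin{lem}\label{lem:annulus}
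There is a probability measure $\alpha$ on labelings of $\bA$ under which the stars of $U_I$ have law $W_{U_I}$, for every interval $I$ with at most $10M$ edges. The fan at each boundary vertex then has the walk law.
\end{lem}

\begin{proof}
The measures $W_I$ define a Markov chain of labeled stars along $L$, which is stationary under the shift by two edges. By Lemma~\ref{lem:star}(1) and (E2), a labeled star can have any two labeled edge stars at opposite edges, provided they agree at the center. The edges of type $\{2,3\}$ in $X$ form a connected graph. So the two-step chain is irreducible and aperiodic, and it mixes exponentially fast. Apply Lemma~\ref{lem:cycle}(2) to its windows of $10M$ edges. This gives a measure $\alpha_0$ on labelings of the stars along the core $c$ of $\bA$, with the law $W_I$ on each interval $I$ as in the statement.

Add the other inner vertices in order of increasing distance from the core. Label each new star by $\nu$, conditioned on the fan that is already labeled. Each vertex is removable when it is added, so the resulting measure is $\alpha=\alpha_0W_U/W_c$, where $U$ is the set of all inner vertices of $\bA$. This formula does not depend on the order within a layer.

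The set $U_I$ is closed under taking parents. We may therefore remove the vertices outside $U_I\cup c$, starting from the outermost layer. What remains has weight $\alpha_0W_{U_I}/W_I$, whose marginal on $U_I$ is $W_{U_I}$.

Finally, let $v$ be a boundary vertex, and choose $U_I$ containing its inner neighbors. In $H$, the vertex $v$ is removable from $U_I\cup\{v\}$. Under $W_{U_I\cup\{v\}}$ its star has law $\nu$, by Lemma~\ref{lem:collapse}. Now use Lemma~\ref{lem:star}(2).
\end{proof}

\subsection{Junctions}
A \emph{labeled annulus} $a$ is a labeling $\phi$ of $\bA$ together with an orientation. Its weight is $\alpha(\phi)/2$. A \emph{corner} is a labeled annulus with a chosen boundary vertex, and a \emph{side} is a labeled annulus with a chosen boundary edge. A side is \emph{positive} if the boundary orientation runs along it from color $2$ to color $3$, and \emph{negative} otherwise. Each corner $p$ has a positive side $p^+$, a negative side $p^-$, and a labeled fan $F_p$.

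Give each corner and each side of $a$ the weight $\omega=\alpha(\phi)/(2n_0)$. Then $\omega$ is a probability measure on the corners of each color, and on the sides of each sign.

A \emph{seam} is a pair $(s,s')$ consisting of a positive side and a negative side that are labeled by the same edge $e$ of $X$. Its weight is
\[
q(s,s')=\omega(s)\omega(s')/\pi(e).
\]
By Lemma~\ref{lem:annulus}, $q$ is a probability measure with both marginals equal to $\omega$.

A \emph{junction} of color $i\in\{2,3\}$ is a cyclic sequence $z=(p_1,\dots,p_m)$ of corners of color $i$ such that every $(p_j^+,p_{j+1}^-)$ is a seam. We call these $m$ places its \emph{slots}. The fans $F_{p_j}$ fit together into a labeled star $\phi_z$, which has between $2m$ and $4m$ triangles. Put
\[
J(z)=\nu(\phi_z)\prod_{j=1}^m\frac{\omega(p_j)}{\pi(F_{p_j})}.
\]
This is a rotation-invariant probability measure on the junctions of each color. To sample it, choose $m$ orientations and $m$ boundary vertices of color $i$ uniformly, label the resulting star by $\nu$, and extend each fan to an annulus by $\alpha$. Two consecutive fans have at most $8$ triangles, so the seam in each slot has law $q$. In the notation of Lemma~\ref{lem:cycle}, $\partial J=q$.

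Fix a vertex $x$ of $X$ of color $i$. On the corners labeled by $x$ consider the Markov chain
\begin{equation}\label{eq:chain}
P(p,p')=q(p^+,p'^-)/\omega(p).
\end{equation}
Crossing a random corner amounts to two or four steps in the link of $x$. So (E2) shows that this chain satisfies the hypothesis of Lemma~\ref{lem:cycle} with $k=m$. By Lemma~\ref{lem:star}(1), $J(z)$ is within a factor $2$ of $\pi(x)\prod_jP(p_j,p_{j+1})$.

\subsection{Obstructions}
A \emph{graph of junctions} has a junction at each vertex. Each of its edges joins two slots that hold the same seam and belong to junctions of different colors, and each slot is used at most once. When all slots are used, we get a ribbon graph. Each of its boundary components runs along a boundary circle of one labeled annulus.

Let $\tau$ be a finite tree of junctions. Take a labeled copy of $\bS$ for each boundary line meeting $\tau$, and glue these strips along the seams in the slots of $\tau$. The result is a labeled colored surface $Z_\tau$, in which the vertices of $\tau$ are interior.

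\begin{defn}
An \emph{obstruction} is a pair $(\tau,\sigma)$, where $\sigma$ is a bad geodesic in $Z_\tau$ that meets $\tau$, every vertex of $\sigma$ is inner or lies in $\tau$, and $\tau$ is the smallest subtree containing $\sigma\cap\tau$.
\end{defn}

Between two consecutive visits to $\tau$, the path $\sigma$ either follows an edge of $\tau$ or runs through one strip. In the second case it misses the core, since $D>4K$, and so it separates an arc of $\tau$ from the core. Every vertex of this arc is within distance $D+2$ of the core, and hence within distance $6K$ of $\sigma$. Thus all of $\tau$ lies within $6K$ of $\sigma$. In particular, $\tau$ has at most $M$ vertices.

We root $\tau$ at any of its vertices, and read each of the other junctions starting from the slot that faces the root. Put $J(\tau)=\prod_vJ(z_v)/\prod_eq(e)$, with products over the vertices and the edges of $\tau$. For a junction $z$, let
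\[
h(z)=J(z)^{-1}\sum J(\tau),
\]
where the sum is over the rooted obstructions $(\tau,\sigma)$ with junction $z$ at the root. This is the expected number of obstructions through $z$ in a random tree grown from $z$.

\begin{prop}\label{prop:rare}
For each color, $\sum_zJ(z)h(z)\le M^{-11}$.
\end{prop}

\begin{proof}
The \emph{shape} of $\tau$ is what remains when we forget the labelings, but keep the orientations and the positions of the corners on $\bA$. A strip that has $t$ corners on $\tau$ has $t-1$ sides on edges of $\tau$. Therefore
\begin{equation}\label{eq:tree}
J(\tau)=\prod_{\text{strips}}\frac1{2n_0}\cdot
\Bigg[\prod_{\text{strips}}\alpha(\phi)\prod_{v\in\tau}\frac{\nu(\phi_v)}{\prod_{p\text{ at }v}\pi(F_p)}\prod_{e\subseteq\tau}\pi(\phi e)\Bigg].
\end{equation}
Call a shape with a path $\sigma$ a \emph{candidate} if it meets all the conditions for an obstruction that do not involve labels. The first factor in \eqref{eq:tree} is the probability of the shape when an infinite tree is grown from the root, with a uniform orientation and position for each new strip. In the resulting complex, at most $M$ paths of length at most $4K$ start within $10K$ of the root. So the first factors of all candidates sum to at most $M$.

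It remains to show that, for each candidate, the brackets of the labelings in which $\sigma$ is bad sum to at most $M^{-12}$. Consider one strip. Its inner vertices that lie on $\sigma$ or are adjacent to $\tau$ are within $M+4K+1$ of a single vertex. So they lie in a set $U_I$, where $I$ has at most $10M$ edges. Let $U$ be the union of $\tau$ and these sets. In each strip the span of $U$ is contractible and meets $\tau$ in a path. Hence the whole span of $U$ is contractible.

Sum the bracket over all labels outside the stars of $U$. By Lemma~\ref{lem:annulus}, each factor $\alpha$ becomes $W_{U_I}$. We claim that the result is $W_U$. In the definition of $W_U$, the edges from $v\in\tau$ into a strip, together with the triangles between them, contribute $1/\pi(F_p)$ for the corresponding corner $p$. An edge $e$ of $\tau$ and its two triangles $f,f'$ contribute $\pi(\phi f)\pi(\phi f')/\pi(\phi|_{\st e})=\pi(\phi e)$. This proves the claim, and Proposition~\ref{prop:return} finishes the proof.
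\end{proof}

\section{Removing the obstructions}\label{sec:remove}

Put $\eta=M^{-2}$. We first discard the pieces that make an obstruction too likely. Then we restore the gluing equations exactly, and finally we match the slots.

\subsection{Allowed pieces}
A junction $z$ is \emph{risky} if $h(z)>\eta$. A seam is \emph{risky} if, for one of the two colors, a junction conditioned to hold it in the first slot is risky with probability greater than $\eta$. A side is \emph{risky} if a seam conditioned to contain it is risky with probability greater than $\eta$. By Proposition~\ref{prop:rare} and Markov's inequality, risky junctions, seams and sides have probability at most $M^{-9}$, $2M^{-7}$ and $2M^{-5}$, respectively.

We \emph{reject} a labeling of $\bA$, with both its orientations, if it has a risky side in either orientation, or if its lift to $\bS$ contains a bad geodesic of inner vertices. There are at most $M^3$ such paths to test, up to translation. Each is bad with probability at most $M^{-12}$, by Lemma~\ref{lem:annulus} and Proposition~\ref{prop:return}. So the rejected labelings have probability $O(\eta)$.

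A seam is \emph{allowed} if it is not risky and neither of its annuli is rejected. A junction is \emph{allowed} if it is not risky and all its seams are allowed.

\begin{lem}\label{lem:allowed}
\begin{enumerate}
\item Let $s$ be a side of an annulus that is not rejected. A seam conditioned to contain $s$ is allowed with probability $1-O(\eta)$.
\item A junction conditioned to hold a given allowed seam in a given slot is allowed with probability $1-O(\eta)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The seam is risky with probability at most $\eta$. Its other side has law $\omega$, conditioned on one of the finitely many edges of $X$. So that side is on a rejected annulus with probability $O(\eta)$.

(2) The junction is risky with probability at most $\eta$. Say the given seam is $(p_1^+,p_2^-)$. The conditional law of $(p_3,\dots,p_m)$ is at most $O(1)\prod_{j\ge3}\omega(p_j)$. Under this product measure, each of the other pairs $(p_j^+,p_{j+1}^-)$ is a disallowed seam with probability $O(\eta)$. For the two pairs next to the given slot this is (1), and for the rest it follows from (1) by averaging.
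\end{proof}

\subsection{The gluing equations}

\begin{prop}\label{prop:balance}
There are rational weights $w$ on the allowed seams, and rotation-invariant rational weights $J'$ on the allowed junctions of both colors, such that:
\begin{enumerate}
\item $w=(1+O(\eta))q$ and $J'=(1+O(\eta))J$ on the allowed seams and junctions;
\item $\partial J'=w$ for each color;
\item for each labeled annulus, all its sides have the same total weight under $w$.
\end{enumerate}
\end{prop}

\begin{proof}
Conditions (2) and (3), and rotation invariance, are homogeneous linear equations with integer coefficients. So it is enough to find real weights.

We begin with $w$. Fix an edge $e$ of $X$ of type $\{2,3\}$. Let $\omega_+$ and $\omega_-$ be the restrictions of $\omega$ to the positive and the negative sides labeled $e$ on annuli that are not rejected. Reversing orientations shows that they have the same mass $c=(1-O(\eta))\pi(e)$. Suppose that signed measures $u_\pm$ have the same mass $u_0$, and that $|u_\pm|\le t\omega_\pm$. Then
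\[
c^{-1}u_+\otimes\omega_-+c^{-1}\omega_+\otimes u_--c^{-2}u_0\,\omega_+\otimes\omega_-
\]
has marginals $u_\pm$ and is bounded by $O(t)q$. Delete its entries on disallowed seams. By Lemma~\ref{lem:allowed}(1), this leaves errors in the marginals that have equal mass and are bounded by $O(\eta t)\omega_\pm$.

Start with $u_\pm=\omega_\pm$, for which the displayed measure is $(1+O(\eta))q$, and repeat the construction on the errors. The sum converges to a measure $w$ on the allowed seams, with marginals $\omega_\pm$ and with $w=(1+O(\eta))q$. This gives (3).

Now fix a vertex $x$ of $X$ of color $2$ or $3$, and regard seams at $x$ as steps of the chain \eqref{eq:chain}. By (3), $w$ is a circulation. Let $\xi$ be any circulation that is supported on allowed seams and satisfies $|\xi|\le tq$. Subtract from $\xi$ the multiple of $q=\partial J$ that has the same mass, and apply Lemma~\ref{lem:cycle}(1). We find that $\xi=\partial\mu$ for a rotation-invariant signed measure $\mu$ on junctions, with $|\mu|\le O(t)J$.

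Delete from $\mu$ the disallowed junctions. The error is a new circulation. It vanishes on disallowed seams, since both $\xi$ and the part of $\mu$ that we kept do so. On allowed seams it is bounded by $O(\eta t)q$, by Lemma~\ref{lem:allowed}(2).

Start with the restriction $J_0$ of $J$ to the allowed junctions. By Lemma~\ref{lem:allowed}(2), the circulation $\xi=w-\partial J_0$ is as above, with $t=O(\eta)$. Repeating the correction gives a convergent series, whose sum is the required $J'$.
\end{proof}

\subsection{Matching the slots}
We use the lopsided local lemma for random bijections~\cite{ES,LS} in the following form. Choose finitely many bijections between finite sets, independently and uniformly, and consider events each of which prescribes some matched pairs. Suppose that, for each event, the events sharing an element with it have total probability at most $1/4$. Then with positive probability none of the events occurs.

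\begin{prop}\label{prop:graph}
There is a nonempty finite graph $T$ of allowed junctions, with all slots used, such that:
\begin{enumerate}
\item no subtree of the universal cover of a component of $T$ is the tree of an obstruction;
\item for each labeled annulus, the boundary of $T$ covers its two boundary circles with the same total degree.
\end{enumerate}
\end{prop}

\begin{proof}
Let $n$ be a large multiple of the denominators in Proposition~\ref{prop:balance}, and take $nJ'(z)$ vertices carrying each junction $z$. An allowed seam $y$ then fills $nm\,w(y)$ slots of each color. Match these two sets of slots by a uniform bijection, independently for each $y$. Every outcome satisfies (2), by Proposition~\ref{prop:balance}(3).

We wish to avoid two kinds of events: cycles of length at most $M$, and embedded copies of trees of obstructions. Each event involves at most $M$ vertices. No tree of an obstruction is a single allowed junction $z$, since $h(z)\le\eta<1$.

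Fix a vertex, with junction $z$, and let $n\to\infty$ with $K$ fixed. The short cycles through this vertex have total probability tending to zero. The expected number of copies of a rooted tree $\tau$ at this vertex tends to $\prod_{v\ne\mathrm{root}}J'(z_v)/\prod_ew(e)$. If $\tau$ is the tree of an obstruction, this is at most
\[
(1+O(\eta))^{2M}J(\tau)/J(z)\le2J(\tau)/J(z),
\]
because $\eta=M^{-2}$. So for large $n$ the events involving the vertex have total probability at most $2h(z)+\eta\le3\eta$. As $3\eta M<1/4$, the local lemma gives a matching in which no event occurs. The resulting graph $T$ has girth greater than $M$. Every subtree of its universal cover with at most $M$ vertices therefore embeds in $T$, and (1) follows.
\end{proof}

\section{Closing up the surface}\label{sec:close}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Thicken the ribbon graph $T$ of Proposition~\ref{prop:graph} to a compact oriented surface. Its components have negative Euler characteristic. Each boundary component $b$ covers a boundary circle of a labeled annulus, with some degree $d_b$.

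Let $d$ be a large common multiple of the $d_b$, and cap each $b$ by a disk with a cone point of order $d/d_b$. The resulting orbifolds are hyperbolic, so they are finitely covered by surfaces. Taking disjoint copies, we may cover all of them with the same degree. Remove the preimages of the disks. We obtain a finite cover $T'$ of $T$ in which every boundary component has degree $d$ over its circle. By Proposition~\ref{prop:graph}(2), the two circles of each labeled annulus are covered by equally many boundary components of $T'$. Pair these components, and glue a $d$--fold cover of the annulus to the graph $T'$ along each pair.

Let $\Sigma$ be a component of the result. It is a closed oriented triangulated surface with a labeling $\Sigma\to X$. All its degrees are at least $m$, so $\chi(\Sigma)<0$. Its universal cover $\Pi$ is a union of strips, which meet along copies of the universal covers of the components of $T$. The labeling lifts to a map $\Pi\to\tX$, equivariant under a homomorphism $\rho\colon\pi_1(\Sigma)\to G$.

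We claim that no geodesic $\sigma$ of $\Pi$ is bad. Suppose otherwise. If $\sigma$ meets none of the trees, then it consists of inner vertices of one strip. This is impossible, because the annulus was not rejected. So $\sigma$ meets one of the trees. It meets no other, since its length is at most $4K<D$. Let $\tau$ be the smallest subtree containing the intersection. Then $\sigma$ lies in $Z_\tau$ and is a geodesic there, so $(\tau,\sigma)$ is an obstruction. This contradicts Proposition~\ref{prop:graph}(1).

The $1$--skeleton of $\tX$ is quasi-isometric to $G$, and so is $\delta$--hyperbolic for some $\delta$. We may assume that $K$ was chosen large enough for Lemma~\ref{lem:local}. By the claim, that lemma applies to the image of every geodesic of $\Pi$. Hence $\Pi\to\tX$ is a quasi-isometric embedding. It follows that $\rho$ has finite kernel and quasiconvex image. As $\pi_1(\Sigma)$ is torsion-free, $\rho$ is injective.
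\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:quot}]
The quotient is the deck group of a connected cover of $X$, which has the same links as $X$. Apply Theorem~\ref{thm:main} to this cover.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
With probability tending to $1$, the group is infinite and word-hyperbolic and has property (T)~\cite{Zuk}. In particular it is non-elementary. Its presentation complex has one vertex. The link has $2n$ vertices, $N=3\lfloor n^{3d}\rfloor$ edges and expected degree $\Delta=N/n$.

The adjacency matrix of the link is a sum of independent symmetric matrices of bounded norm, one for each relator. Its variance has norm $O(\Delta)$, and its mean is within $O(\Delta/n)$ of a matrix with equal entries. By the matrix Bernstein inequality~\cite{Tro}, with probability tending to $1$ it is within $O(\sqrt{\Delta\log n})$ of its mean. The degrees are within $O(\sqrt{\Delta\log n})$ of $\Delta$ as well. So the link is an $O(\sqrt{\log n/\Delta})$--expander. Since $d>1/3$, this bound is smaller than a negative power of $n$, and Corollary~\ref{cor:quot} applies.
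\end{proof}

\begin{rem}
\begin{enumerate}
\item The same estimate on links applies to the Linial--Meshulam complex with face probability between $n^{-1+\epsilon}$ and $n^{-1/2-\epsilon}$. With high probability its fundamental group is word-hyperbolic~\cite{BHK}, and is in $\mS$ if it is non-elementary.
\item Stabilizers are allowed in Theorem~\ref{thm:main}. So it applies to every non-elementary hyperbolic triangle of finite groups whose three coset graphs expand well enough. See~\cite{CCKW} for Kazhdan groups of this kind.
\item The number $N$ enters only through (E2): the degree $m$ of the surface must exceed the mixing time of the links, while $\lambda$ must be smaller than a fixed power of $1/m$.
\end{enumerate}
\end{rem}

\begin{prob}
\begin{enumerate}
\item Does Theorem~\ref{thm:main} hold with $(\log_2N)^{-A}$ replaced by an absolute constant?
\item Does it hold for all $\lambda<1/2$, the range of \.Zuk's criterion?
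\end{enumerate}
\end{prob}

\end{document}
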